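\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[mathscr]{euscript}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\DG}{{\mathfrak D}}
\newcommand{\ds}{{\mathscr D}}
\newcommand{\cG}{{\mathfrak c}}
\newcommand{\Aa}{{\mathcal A}}
\newcommand{\Cc}{{\mathcal C}}
\newcommand{\Ee}{{\mathcal E}}
\newcommand{\Gg}{{\mathcal G}}
\newcommand{\Kk}{{\mathcal K}}
\newcommand{\Mm}{{\mathcal M}}
\newcommand{\Nn}{{\mathcal N}}
\newcommand{\PM}{{\mathbb P}}
\newcommand{\EM}{{\mathbb E}}
\newcommand{\RM}{{\mathbb R}}
\newcommand{\ZM}{{\mathbb Z}}
\newcommand{\pf}{\noindent{\bf Proof: }}
\newcommand{\epf}{\hfill$\Box$\medskip}
\newcommand{\st}[1]{\smallskip\noindent #1)- }

\begin{document}

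\title[Spectral gap and Mott's law]{Spectral gap and Mott's law for the many-body hopping dynamics in semiconductors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Lindblad dynamics proposed by Androulakis, Bellissard and Sadel for electrons in an impurity band is studied. When the thermal bath acts on every site, the gap is computed exactly, the whole spectrum is found at low temperature, and local observables are shown to relax in operator norm at the optimal rate. When the bath acts only on two faces of a large cube of side $L$, in dimension $d\geq2$, the gap is shown to be $L^{-2}\exp\{-(1+o(1))(T_0/T)^{1/(d+1)}\}$, and the conductivity is shown to obey Mott's law with the same $T_0$. No mean-field approximation is made. The constant $T_0$ is given by a percolation threshold. It lies strictly between the value given by the Miller-Abrahams network and the value predicted by Agam and Aleiner.
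\end{abstract}

\maketitle

\noindent{\footnotesize{\em Essentially, all models are wrong, but some are useful.} (G. Box and N. Draper)}

\section{Introduction}

\noindent This article concerns the speed at which electrons hopping between impurities return to equilibrium. Androulakis, Bellissard and Sadel \cite{ABS} described such electrons by a Lindbladian with two parts: phonon-assisted hopping, and exchange with a thermal bath at a rate $\Gamma_\star$ on every site. Their main theorem states that, in the GNS representation, zero is a simple eigenvalue followed by a gap of at least $\Gamma_\star/2$, and of at least $\Gamma_\star$ on functions of the occupation numbers. Theorem~\ref{th-bulk} below gives the optimal form of this statement. The gap is almost surely equal to an explicit number $\gamma>\Gamma_\star/2$, and at low temperature the spectrum is $\{0\}\cup[\gamma,\infty)$. The rate $\gamma$ also governs convergence in operator norm, hence from every initial state.

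The number $\gamma$ does not depend on the hopping, and it vanishes with $\Gamma_\star$. To see the hopping, one must drop the hypothesis that the bath acts in the bulk. The main result, Theorem~\ref{th-mott}, treats a cube of side $L$ which touches the bath only through two opposite faces. If $g_L$ is the gap and $G_L$ the conductance, then for $d\geq2$, as $L\to\infty$ and then $T\to0$,
$$
L^2g_L\,,\;\;L^{2-d}G_L\;=\;\exp\Big\{-(1+o(1))\Big(\frac{T_0}{T}\Big)^{1/(d+1)}\Big\}\,,\qquad k_BT_0=\frac{\lambda_c}{n_Fr^d}\,.
$$
Here $n_F$ is the density of states, $r$ is the localization length and $\lambda_c$ depends only on $d$. This is the law of Mott \cite{Mott}, whose derivation was the goal set in \cite{ABS} for this model.

The earlier rigorous work on Mott's law concerns one-body substitutes for the electron gas, namely the resistor network of Miller and Abrahams \cite{MA,AHL} and the associated random walk. Lower and upper bounds were proved in \cite{FSS} and \cite{FM}. Faggionato \cite{Fa} identified the constant for these substitutes as the percolation threshold $\lambda_{MA}$ of the network, using \cite{FMi} for energies of one sign and a further percolation result for both signs. For the exclusion process itself, diffusive behavior is known for nearest-neighbor hopping at fixed temperature \cite{FMa,Q}, but no proof of Mott's law seems to be available. The network neglects correlations created by the Pauli principle \cite{Ri}. Agam and Aleiner \cite{AA} argued that these correlations decouple electrons from holes at leading order, so that the constant should be the threshold $\lambda_+$ of the network of sites lying above the Fermi level. Theorem~\ref{th-strict} shows that neither value is the right one:
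$$
\lambda_{MA}<\lambda_c<\lambda_+\,.
$$

The new tool is a percolation of world lines, called {\em threads}. A thread follows a unit of charge forward in time while it is an electron and backward in time while it is a hole. Every periodic history of the gas splits into threads, which gives the upper bounds. A thread can be executed whatever the other electrons do, which gives the lower bounds. The percolation analysis adapts the methods of \cite{DRT}, \cite{GM}, \cite{ACCFR} and \cite{AG}.

\section{Hopping in the impurity band}

\subsection{Description of the Model}

Each site of $\ZM^d$ is an impurity with probability $p\in(0,1)$, and each impurity has an energy $\epsilon_x$ uniform in a compact interval $\Delta$. All these variables are independent. The chemical potential $\mu$ is interior to $\Delta$, $n_F=p/|\Delta|$ and $\beta=1/k_BT$. The observables form the CAR algebra generated by the $a_x$, with $x$ an impurity, and $n_x=a_x^\dag a_x$. The jump operators of \cite{ABS} are $\Gamma_{x\to y}^{1/2}a_y^\dag a_x$, $\Gamma_{x\to\star}^{1/2}a_x$ and $\Gamma_{\star\to x}^{1/2}a_x^\dag$, where
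$$
\Gamma_{x\to y}=\kappa\,e^{-|x-y|/r-\beta(\epsilon_y-\epsilon_x)^+},\quad
\Gamma_{x\to\star}=\Gamma_\star e^{-\beta(\mu-\epsilon_x)^+},\quad
\Gamma_{\star\to x}=\Gamma_\star e^{-\beta(\epsilon_x-\mu)^+}.
$$
The norm is Euclidean. The constant $\kappa>0$ is written $\Gamma_0/Z$ in \cite{ABS}, and its value is irrelevant here. With $d_A$ the degree of $A$, the dissipation operator is the sum over all jump operators $J$
$$
\DG(A)=\sum_J\Big(\tfrac12\{J^\ast J,A\}-(-1)^{d_Jd_A}J^\ast AJ\Big)\,.
$$
The equilibrium state $\rho$ is the gauge invariant product state with $\rho(n_x)=\nu_x=(1+e^{\beta(\epsilon_x-\mu)})^{-1}$. The coherent evolution is isometric, preserves $\rho$ and commutes with $\DG$, so it will be omitted. In the GNS representation, $\DG$ defines a positive self-adjoint operator $\ds$. The closed subspace spanned by functions of the $n_x$ with zero mean is denoted by $\Kk$. Set
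$$
\gamma_x=\frac{\Gamma_{x\to\star}+\Gamma_{\star\to x}}2=\frac{\Gamma_\star}2\big(1+e^{-\beta|\epsilon_x-\mu|}\big),\qquad
\gamma=\frac{\Gamma_\star}2\min_{\epsilon\in\Delta}\big(1+e^{-\beta|\epsilon-\mu|}\big).
$$
Functions of the $n_x$ are identified with functions $f(\eta)$ of a configuration, $\eta_x\in\{0,1\}$. On them $\rho$ is a product measure $\pi$, and $\DG$ acts as $\Mm f(\eta)=\sum\Gamma\,(f(\eta)-f(\eta'))$. The sum runs over the allowed {\em moves} $\eta\to\eta'$, which are hops, creations and annihilations, and $\Gamma$ is the rate of the move. This is an exclusion process, reversible for $\pi$.

\subsection{Samples with Contacts}

Let $\Lambda_L$ be the set of impurities in $\{1,\dots,L\}^d$. The {\em contacts} $\Lambda^-$ and $\Lambda^+$ consist of those with first coordinate $1$ and $L$. The operator $\DG_L$ contains all hops inside $\Lambda_L$, but bath terms only on the contacts. Its gap $g_L$ is its second lowest eigenvalue, counted with multiplicity. Put $\nabla_xf=f|_{\eta_x=1}-f|_{\eta_x=0}$ and
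$$
F_x(f)^2=\pi\big[(\nabla_xf)^2\big],\qquad
D_{xy}(f)^2=\pi\big[(f|_{\eta_x=1,\eta_y=0}-f|_{\eta_x=0,\eta_y=1})^2\big].
$$
The Dirichlet form of $\Mm$ is $\Ee=\Ee^{kin}+\Ee^-+\Ee^+$, where
$$
\Ee^{kin}=\sum_{\{x,y\}}\Ee_{xy},\qquad\Ee_{xy}=\Gamma_{x\to y}\nu_x(1-\nu_y)D_{xy}^2,\qquad
\Ee^\pm=\sum_{x\in\Lambda^\pm}\Gamma_{x\to\star}\nu_xF_x^2\,.
$$
Now give $\Lambda^-$ the chemical potential $\mu+u/\beta$, and let $I(u)$ be the stationary particle current entering there. The conductance is $G_L=I'(0)$, in units of $e^2\beta$. With $\Nn=\sum_xn_x$,
\begin{equation}\label{eq-dir}
G_L=\min_f\Gg(f),\qquad\Gg(f)=\Ee^{kin}(f)+\Ee^-(f-\Nn)+\Ee^+(f)\,.
\end{equation}
Indeed, write the stationary measure as $\pi(1+uf_0+O(u^2))$. For a move $m:\eta\to\eta'$ let $c(m)=\pi(\eta)\Gamma$, and let $\phi(m)\in\{0,\pm1\}$ be the number of electrons received from the left bath. To first order the net flux through $m$ is $u\,c(m)(\phi(m)-f_0(\eta')+f_0(\eta))$. Stationarity says that this flux has no divergence, which is the Euler equation for $\Gg$. Pairing the flux with $\phi$ then gives $I'(0)=\Gg(f_0)$.

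\subsection{Mott's Scales}\label{ssect-scale}

Given $\lambda>0$, let
\begin{equation}\label{eq-zeta}
\zeta=\zeta(\lambda)=\Big(\frac{\lambda\beta}{n_Fr^d}\Big)^{1/(d+1)},\qquad e_x=\frac{\beta(\epsilon_x-\mu)}{\zeta}\,.
\end{equation}
In Sections~\ref{sect-thread} and \ref{sect-mott}, lengths are measured in units of $r\zeta$ unless lattice spacings are mentioned. A site is {\em excited} if it is occupied and $e_x>0$, or empty and $e_x<0$. If $E(\eta)$ is the sum of $|e_x|$ over the excited sites, then $\pi(\eta)=\mathcal Z^{-1}e^{-\zeta E(\eta)}$ with $\mathcal Z\geq1$. A hop $m:\eta\to\eta'$ from $x$ to $y$ therefore has
\begin{equation}\label{eq-c}
c(m)=\kappa\,\mathcal Z^{-1}\exp\big\{-\zeta\big(|x-y|+\max(E(\eta),E(\eta'))\big)\big\}\,.
\end{equation}
For large $\beta$, a lattice site is an impurity with $|e_x|\leq2$ with probability $4\lambda(r\zeta)^{-d}$, and $e_x$ is then uniform. The Poisson approximation of Bernoulli variables gives the following coupling.

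\smallskip
\noindent{\bf (P)} {\em In a window of fixed size, with probability tending to one as $\beta\to\infty$, uniformly in the position of the window, these impurities are obtained from a Poisson process of intensity $\lambda$ on $\RM^d\times[-2,2]$ by moving each point by $o(1)$ and keeping its energy.}

\smallskip
\noindent If only a periodic fraction of the lattice is used, $\lambda$ is multiplied by that fraction.

Constants $c,C$ may depend on the parameters of the model and on the numbers $\lambda,\delta$ fixed below, but not on $\beta$, $L$ or the disorder. The notation $L^{o(1)}$ refers to $L\to\infty$ at fixed $\beta$.

\section{The return to equilibrium}

\noindent This section reduces the quantum dynamics to classical ones, and then treats the case of a bath acting everywhere.

\begin{proposition}\label{prop-sector}
Let $\DG_\Lambda$ contain the hops inside a finite set $\Lambda$ of impurities and the bath terms on $\Lambda^\star\subset\Lambda$. For disjoint $X,Y\subset\Lambda$, put $S=X\cup Y$ and $a_{X,Y}=\prod_{x\in X}a_x^\dag\prod_{y\in Y}a_y$. If $f$ is a function of the occupation numbers in $\Lambda\setminus S$, then
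$$
\DG_\Lambda(a_{X,Y}f)=a_{X,Y}\,(\Mm_{\Lambda\setminus S}+V_{X,Y})f\,,
$$
where $\Mm_{\Lambda\setminus S}$ contains the moves not involving $S$, and
\begin{align*}
V_{X,Y}=\sum_{x\in S\cap\Lambda^\star}\gamma_x&+\frac12\sum_{x\in S,\,y\in\Lambda\setminus S}\big(\Gamma_{x\to y}(1-n_y)+\Gamma_{y\to x}n_y\big)\\
&+\frac12\sum_{x\in X,\,y\in Y}(\Gamma_{x\to y}+\Gamma_{y\to x})\,.
\end{align*}
In particular $\|e^{-t\DG_\Lambda}(a_{X,Y}f)\|\leq e^{-t\min V_{X,Y}}\|a_{X,Y}f\|$.
\end{proposition}

\pf A jump operator $J$ not involving $S$ commutes with $a_{X,Y}$ in the graded sense, so its term acts on $f$ alone. If $J$ involves $x\in S$, then $J^\ast a_{X,Y}fJ=0$, because this product contains $a_x^2$ or $(a_x^\dag)^2$ after reordering. Only the anticommutator remains. The relations $n_xa_x^\dag=a_x^\dag$, $a_xn_x=a_x$ and $a_x^\dag n_x=n_xa_x=0$ turn it into the corresponding term of $V_{X,Y}$. The last claim follows from $\|a_{X,Y}f\|=\|f\|_\infty$ and the maximum principle.
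\epf

\noindent These {\em sectors} $(X,Y)$ span the local algebra and are orthogonal for $\rho$. Hence $\DG_\Lambda$ is self-adjoint, and its eigenvalues in the sector $(X,Y)$ are at least $\min V_{X,Y}$.

\begin{theorem}\label{th-bulk}
Let the bath act on every impurity.

\noindent(i) For every disorder, every $\beta>0$, $t\geq0$ and every observable $A$ supported by $k$ impurities,
$$
\|e^{-t\DG}A-\rho(A)\|\leq Ck\,e^{-\gamma t}\|A\|\,.
$$
If $A$ is even, the bound $Ck^2(1+t)^de^{-2\gamma t}\|A\|$ also holds.

\noindent(ii) Almost surely, zero is a simple eigenvalue of $\ds$, the gap equals $\gamma$, and the bottom of the spectrum on $\Kk$ equals $2\gamma$.

\noindent(iii) If $\beta$ is large enough, then almost surely the spectrum of $\ds$ is $\{0\}\cup[\gamma,\infty)$, and its spectrum on $\Kk$ is $[2\gamma,\infty)$.
\end{theorem}

\pf 1)- A jump term annihilates the observables whose support it does not meet, and otherwise enlarges the support by at most one site. The total rate of the jumps meeting a given site is bounded. So $\|\DG_\Lambda^jA\|\leq C^jk(k+1)\cdots(k+j-1)\|A\|$, uniformly in $\Lambda$. As in \cite[Section 4.3]{ABS}, the contractions $e^{-t\DG_\Lambda}$ therefore converge strongly to $e^{-t\DG}$. Local observables are analytic vectors for $\ds$, so $e^{-t\ds}$ extends $e^{-t\DG}$. It is enough to prove (i) for $\DG_\Lambda$ with $\Lambda^\star=\Lambda$.

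\st2 The components $a_{X,Y}f_{X,Y}$ of $A$ are Fourier coefficients for the automorphisms $a_x\mapsto e^{\imath\varphi_x}a_x$, so their norms are at most $\|A\|$. By Proposition~\ref{prop-sector}, those with $S\neq\emptyset$ contribute at most $\{(1+2e^{-\gamma t})^k-1\}\|A\|$. Let $b=2ke^{-\gamma t}$. If $b>1$, then (i) follows from the trivial bound $2\|A\|$. If $b\leq1$, the contribution is at most $2b\|A\|$. It is at most $b^2\|A\|$ for even $A$, since then $|S|\geq2$.

\st3 For $f=f_{\emptyset,\emptyset}$, run the exclusion process from all initial configurations with the same Poisson clocks. This basic coupling preserves the order \cite{Li}. Let $u_s(y)$ be the probability that the processes started full and empty differ at $y$ at time $s$. Then $\|e^{-t\Mm}f-\pi(f)\|\leq2\|f\|\sum_xu_t(x)$, the sum running over the support of $A$. Fix $x$, and put $w(y)=e^{-a|y-x|}$ with $a=1/(2r(1+t))$. The bath removes a discrepancy at $y$ at the rate $2\gamma_y$, and hops only displace discrepancies. Hence
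\begin{align*}
\frac{d}{ds}\sum_yw(y)u_s(y)&\leq-2\gamma\sum_yw(y)u_s(y)+\sum_{y,z}\Gamma_{y\to z}|w(z)-w(y)|\big(u_s(y)+u_s(z)\big)\\
&\leq(Ca-2\gamma)\sum_yw(y)u_s(y)\,,
\end{align*}
because $|w(z)-w(y)|\leq(e^{a|y-z|}-1)\min(w(y),w(z))$. Thus $u_t(x)\leq C(1+t)^de^{-2\gamma t}$. Since $\gamma\geq\Gamma_\star/2$, this proves (i). By the spectral theorem, $\ds\geq\gamma$ on the orthogonal complement of the identity, and $\ds\geq2\gamma$ on $\Kk$.

\st4 For a single impurity, $a_x$ and $n_x-\nu_x$ are eigenvectors with eigenvalues $\gamma_x$ and $2\gamma_x$. For two impurities with equal energies, put $\kappa'=\kappa e^{-|x-y|/r}$. Then $a_x$ and $n_x-n_y$ are eigenvectors with eigenvalues $\gamma_x+\kappa'/2$ and $2(\gamma_x+\kappa')$. Almost surely the disorder contains copies of any finite collection of such clusters, arbitrarily far from each other and from all other impurities, with energies arbitrarily close to prescribed ones. Products of the above eigenvectors then form Weyl sequences. Since $\gamma_x$ ranges over $\mathcal I=[\gamma,\Gamma_\star]$, the spectrum contains $\mathcal I+\kappa'/2$ and $j\mathcal I$ for all $j\geq1$. The spectrum on $\Kk$ contains $2(\mathcal I+\kappa')$ and $2j\mathcal I$. This proves (ii).

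Fix $x-y$ so that $\kappa'\leq\Gamma_\star/4$. For large $\beta$, $2\gamma-\Gamma_\star\leq\kappa'/2$. Then $3\gamma\leq2\Gamma_\star$, so the intervals $j\mathcal I$ with $j\geq2$ cover $[2\gamma,\infty)$. Both $\mathcal I+\kappa'/2$ and $\mathcal I+\kappa'$ contain $[\Gamma_\star,2\gamma]$. This proves (iii).
\epf

\begin{rem}
The lower bound $\gamma$ on the gap can already be read from the eigenvalues of the bath part computed in \cite{ABS}. Convergence from any initial state is stated there without a rate. The argument given for it uses the invariance of the local algebras, which fails for the hopping part. Part (i) does not need this invariance.
\end{rem}

\section{Threads}\label{sect-thread}

\noindent This section defines $\lambda_c$, describes the two phases of the corresponding percolation problem, and compares it with resistor networks. From now on $d\geq2$.

\subsection{Definition}

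Consider a locally finite set of {\em sites} in $\RM^d$ with nonzero energies $e_x$.

\begin{definition}
A {\em thread} is a polygonal line $x_0,\dots,x_k$, together with distinct real times $t_1,\dots,t_k$. The step $x_{i-1}\to x_i$ takes place at time $t_i$. The ends $x_0,x_k$ are arbitrary points, while the interior vertices are sites. For $0<i<k$, let $I_i$ be the closed interval with endpoints $t_i$ and $t_{i+1}$. It is required that

(T1) $e_{x_i}(t_{i+1}-t_i)>0$ for $0<i<k$,

(T2) intervals attached to different visits of the same site are disjoint.

\noindent With $W(t)=\sum_{0<i<k}|e_{x_i}|\,{\bf 1}(t\in I_i)$, the {\em cost} of the thread is
$$
\max_{1\leq i\leq k}\Big\{|x_i-x_{i-1}|+\max\big(W(t_i-),W(t_i+)\big)\Big\}\,.
$$
The thread is {\em cheap} if its cost is at most $1$.
\end{definition}

\noindent Suppose that the interior sites are unexcited, and that an electron hops along each step at the prescribed time. By (T1) and (T2), each hop is allowed at the interior sites, and $x_i$ is excited during $I_i$. In the end one electron has gone from $x_0$ to $x_k$, and nothing else has changed. Two further facts will be used constantly. Reversing both the line and the time preserves the cost. Any sub-arc of a thread is a thread of no larger cost.

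Let the sites form a Poisson process of intensity $\lambda$ on $\RM^d\times[-2,2]$. Let $\theta_n(\lambda)$ be the probability that a cheap thread joins the closed unit ball to $\{|x|\geq n\}$, and set
$$
\lambda_c=\inf\{\lambda\,;\,\inf_n\theta_n(\lambda)>0\}\,.
$$
Cheap threads have steps of length at most $1$. Conversely, a self-avoiding path with steps at most $1/2$ and energies in $(0,1/2)$ becomes a cheap thread when given increasing times. Comparison with Boolean percolation gives $0<\lambda_c<\infty$.

The following facts about an increasing event $\Cc$, depending on a Poisson process in a bounded region, can be found in \cite[Chapters 18--20]{LP}. Call a marked point $y$ {\em pivotal} if $\Cc$ fails, but holds once $y$ is added. Then $\partial_\lambda\PM(\Cc)=\int\PM(y\mbox{ pivotal})\,dy$. The Poincar\'e inequality states that ${\rm Var}({\bf 1}_\Cc)\leq\lambda\int\PM(y\mbox{ pivotal})\,dy$. The Harris inequality states that increasing events are positively correlated.

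\subsection{The Subcritical Phase}

\begin{proposition}\label{prop-sub}
If $\lambda<\lambda_c$, then $\theta_n(\lambda)$ decays exponentially in $n$.
\end{proposition}

\pf The method is that of \cite{DRT}. Take as independent coordinates the configurations in the unit cubes $Q$ meeting the ball of radius $n\geq3$. The inequality of \cite{OSSS}, in the form stated in \cite[Section 2.3]{DRT}, reads $\theta_n(1-\theta_n)\leq\sum_Q\delta_Q\,{\rm Inf}_Q$. Here $\delta_Q$ is the probability that a given algorithm determining the event reveals $Q$, and ${\rm Inf}_Q$ is the probability that resampling $Q$ changes the outcome. The Poincar\'e inequality in each cube gives $\sum_Q{\rm Inf}_Q\leq2\lambda\theta_n'$.

For $1\leq k\leq n$, let $S_k$ be the sphere of radius $k$. Reveal a cube whenever it is within distance $1$ of $S_k$, or of a cheap thread starting on $S_k$ whose interior sites are already revealed. By induction on the number of steps, this finds all cheap threads in the ball which start on $S_k$. A thread realizing the event splits into two such threads, so the event is determined. Covering the neighborhood of $Q$ by unit balls gives $\delta_Q\leq C\theta_j$, with $j=\lfloor{\rm dist}(Q,S_k)\rfloor-2$ and $\theta_j=1$ for $j\leq2$. Also $1-\theta_n\geq c$, since the ball of radius $3$ may contain no site. Averaging over $k$ gives
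$$
\theta_n'\geq c\,n\,\theta_n\Big/\sum_{j=0}^{n-1}\theta_j\,,
$$
locally uniformly in $\lambda>0$. So a constant multiple $f_n$ of $\theta_{n+3}$ satisfies $f_n'\geq nf_n/\sum_{j<n}f_j$. By \cite[Lemma 3]{DRT}, a bounded converging sequence of increasing differentiable functions with this property has a threshold below which it decays exponentially and above which its limit is positive. This threshold must be $\lambda_c$.
\epf

\subsection{The Supercritical Phase}

The next result concerns the impurities themselves, rescaled as in Section~\ref{ssect-scale}.

\begin{proposition}\label{prop-chains}
Let $\lambda>\lambda_c$ and $0<\delta<1/10$. There is $M$ such that, for each large $\beta$, almost surely for all large $L$, the following holds. There is a set of impurities in $\Lambda_L$, called {\em hubs}, with $|e|\leq\delta$ and with at most $C$ of them in any unit cube. There are at least $cL^{d-1}\zeta^{1-d}$ disjoint sequences of distinct hubs, called {\em chains}, such that:

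\noindent(a) consecutive hubs are joined by a thread of cost at most $1+3\delta$ with at most $M$ steps, whose interior sites are in $\Lambda_L$ and are not hubs;

\noindent(b) each chain has at most $CL$ hubs, and its two ends are within $\log L$ lattice spacings of the left and of the right face respectively;

\noindent(c) to each $x\in\Lambda_L$ one can assign a chain and a hub $u(x)$ on it, within $(\log L)^3$ lattice spacings of $x$, so that no chain receives more than $CL\zeta^{d-1}$ impurities.
\end{proposition}

\pf The proof is a dynamic renormalization in the manner of \cite{GM}.

\st1 {\em Layers.} Choose $N>98$ with $\lambda(1-98/N)>\lambda_c$. For $1\leq j\leq98$, the {\em layer} $j$ consists of the lattice sites whose first coordinate is $j$ modulo $N$. The {\em main sites} are the impurities outside the layers with $|e|\leq2$. Divide space into cubic {\em cells} of diameter $\delta$. In each cell and each layer select, if there is one, an impurity with $|e|\leq\delta$. These are the hubs. Two hubs are {\em linked} if they are joined by a thread of cost at most $1+3\delta$, with at most $M$ steps and main interior sites.

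Until step 6, each hub is deleted independently with probability $1/2$. There is $q>0$ such that, for large $\beta$, a cell contains a remaining hub of a given layer with probability at least $q$, and contains no main site with probability at least $q$. Different cells, different layers and the main sites are independent.

Call a thread {\em good} if it has cost at most $1+\delta$, at most $M$ steps and main interior sites. Hubs in the closed cells containing the ends of a good thread are linked. So are hubs in touching cells.

\st2 {\em A finite size estimate.} Given $\vartheta>0$, there is $m$ such that for all $n>2m$, some $M$ and all large $\beta$, the following holds. If $n/2\leq|x-z|\leq2n$, then
\begin{equation}\label{eq-fs}
\PM\big(\mbox{a good thread in $B(x,|x-z|+1)$ joins $B(x,m)$ to $B(z,n/10)$}\big)\geq1-\vartheta\,.
\end{equation}
To see this, consider the Poisson process of intensity $\lambda(1-98/N)$, and let $\vartheta'>0$. By ergodicity, for large $m$, cheap threads join $B(x,m)$ to all larger spheres around $x$ with probability at least $1-\vartheta'$. For large $M$, the sphere of radius $2n$ is therefore reached in at most $M$ steps with probability at least $1-2\vartheta'$. Stop the thread on the sphere of radius $|x-z|$. This sphere is covered by $K=K(d)$ rotated copies of $B(z,n/10)$. By rotation invariance and the Harris inequality, $B(z,n/10)$ is reached with probability at least $1-(2\vartheta')^{1/K}$. Then (P) gives \eqref{eq-fs}.

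\st3 {\em The exploration.} Let $v$ range over $\{0,\dots,\ell\}\times\{1,\dots,w\}\subset\ZM^d$. The union of the balls $B(nv,4n)$ is called a {\em strip}. Attach two layers to each class of $v$ modulo $7$. The vertex $v$ will use only its own two layers, and only in the cells meeting $B(nv,3n)$. Different vertices thus use independent hubs.

A growing set $H$ of hubs is constructed. Let $\Aa$ be the union of the good threads starting in the closed cells that contain a hub of $H$. It includes these cells. Let $U$ be the union of the cells within distance $2$ of $\Aa$. Steps are shorter than $2$, so $\Aa$ and $U$ are found by revealing only the main sites in $U$. Given the past, the main sites outside $U$ and the unused layers keep their original law.

To {\em insert} a layer at $v$ means to reveal its hubs in the cells meeting $B(nv,3n)$, and to add to $H$ those whose cell is joined to $\Aa$ by a sequence of touching cells containing such hubs. Each new hub is connected to the former $H$ by links. Say that a ball is {\em filled} by a set of hubs if each cell meeting it contains one of them. A ball of radius $t$ is filled by a given layer with probability at least some $q_t>0$. If such a ball is centered on $\Aa$ and lies in $B(nv,3n)$, then it is filled by $H$ after the insertion.

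A vertex $v$ of column $0$ {\em succeeds} if its first layer fills a ball $B(y,m)$ with $|y-nv|\leq n/4$. The hubs filling one such ball are then put into $H$. For large $n$ this has probability at least $63/64$. Afterwards, as long as some untreated vertex $v$ has a successful neighbor, treat it by inserting its two layers in turn. It {\em succeeds} if $H$ then fills a ball $B(y,m)$ with $|y-nv|\leq n/4$. At all times, each point of $\Aa$ is joined by a curve in $\Aa$ to one of the initial balls.

\st4 {\em Each treatment succeeds with conditional probability at least $63/64$.} The successful neighbor provides a ball $B(x,m)\subset U$ with $3n/4\leq|x-nv|\leq5n/4$. Put $\mathcal T=B(nv,n/10)$, and let $U^+$ be the union of the cells within distance $2$ of $U$. The first insertion should bring $\Aa$ within distance $5$ of $\mathcal T$. This is already so if $U^+$ meets $\mathcal T$, so assume that it does not.

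Call {\em gate} a cell of $U^+\setminus U$ from which a good thread in $B(x,|x-nv|+1)$ reaches $\mathcal T$, with all its interior sites outside $U^+$. The set of gates depends only on the main sites outside $U^+$, so its conditional law is the same as if $U$ were deterministic. For deterministic $U$, the last vertex in $U^+$ of a thread as in \eqref{eq-fs}, with $z=nv$, is a main site lying in a gate. All gates are free of main sites with conditional probability at least $q^{\#{\rm gates}}$. Hence $\EM\,q^{\#{\rm gates}}\leq\vartheta$, and there are fewer than $k$ gates with probability at most $\vartheta q^{-k}$.

Each gate lies in a ball of radius $5$ centered on $\Aa$ and contained in $B(nv,3n)$. Among $k$ gates, at least $ck$ have balls meeting disjoint sets of cells. If the first layer fills one of these balls, then $\Aa$ reaches $\mathcal T$. This fails with probability at most $(1-q_5)^{ck}$.

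Once $\Aa$ is within distance $5$ of $\mathcal T$, it contains a curve from there to the outside of $B(nv,n/4)$. It thus contains $cn/m$ points of this ball at mutual distances larger than $2m+2$. The second layer fills the ball of radius $m$ around one of them, except with probability $(1-q_m)^{cn/m}$. Choose $k,\vartheta,m,n,M$ in this order, so that each of the three failure probabilities is below $1/200$.

\st5 {\em One crossing.} Suppose that no vertex of column $\ell$ succeeds. By planar duality, a path of treated unsuccessful vertices, with diagonal steps allowed, joins the bottom row to the top row. Considering its first $w$ vertices bounds the probability of this by $(\ell+1)8^w64^{-w}$. Outside this event there is a {\em crossing}, namely a sequence of linked hubs in the strip, starting in a ball $B(nv,n/2)$ of column $0$ and ending in such a ball of column $\ell$.

\st6 {\em Many crossings.} The argument is that of \cite{ACCFR}. Suppose that the full set of hubs has fewer than $w$ disjoint crossings. By Menger's theorem, fewer than $w$ hubs meet all crossings, and they are all deleted with probability at least $2^{-w}$. So this case has probability at most $(\ell+1)4^{-w}$.

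Take $w=\lceil(\log L)^2\rceil$. Fill the sample with disjoint parallel translates of the strip, as long as possible and at distance at least $2M$ from the boundary, and keep only the hubs in them. There are of the order of $(L/\zeta)^{d-1}/w$ strips. By the Borel-Cantelli lemma, for large $L$ each has $w$ disjoint crossings. A strip contains at most $C\ell w$ hubs, so half of these crossings have at most $2C\ell\leq C'L$ hubs. These are the chains. For (c), assign each impurity to the nearest strip, and share the at most $CLw\zeta^{d-1}$ impurities of a strip evenly among its chains. Every chain runs along the whole strip with bounded steps, so it has a hub within distance $Cw$ of each of them.
\epf

\subsection{Comparison with Resistor Networks}

In the Miller-Abrahams graph, two sites are adjacent if
$$
|x-y|+\tfrac12\big(|e_x|+|e_y|+|e_x-e_y|\big)\leq1\,.
$$
Let $\lambda_{MA}$ be its percolation threshold for the Poisson process. Let $\lambda_+$ be the threshold of its restriction to the sites with $e>0$. By (T1), each step of a cheap thread between interior sites is an edge of this graph. The proof of Proposition~\ref{prop-sub} applies verbatim to paths in this graph. The following result is not needed in Section~\ref{sect-mott}.

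\begin{theorem}\label{th-strict}
$\lambda_{MA}<\lambda_c<\lambda_+$.
\end{theorem}

\pf The strategy is that of \cite{AG}. Only sites with $|e|<1$ are kept. Let each $z\in\ZM^d$ be {\em active} with probability $s$, independently, and let $Q_z$ be the unit cube centered at $z$.

\st1 {\em Graph I.} Call an edge $\{x,y\}$ {\em blocked} if $e_xe_y<0$ and no third site is within distance $1-|e_x|-|e_y|$ of $x$ or $y$. Graph I is the Miller-Abrahams graph without the blocked edges whose midpoint lies in an inactive cube.

The step $i$ of a cheap thread cannot be a blocked edge $\{x,y\}$ if $3\leq i\leq k-2$. Indeed, $I_{i-1}$ and $I_i$ would lie on the same side of $t_i$. Consider whichever of $t_{i-1},t_{i+1}$ is closer to $t_i$. On one side of this time, $W\geq|e_x|+|e_y|$. The corresponding step therefore joins $x$ or $y$ to a site within distance $1-|e_x|-|e_y|$, and this is a third site by (T2). So graph I percolates for every $s$ when $\lambda>\lambda_c$.

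\st2 {\em Graph II.} Take the Miller-Abrahams graph on the positive sites. For each active $z$, also join any two sites of $B(z,0.65)$ with $e\leq0.1$.

Activity can be realized by the presence in $B(z,0.05)$ of a site $y$ with $-0.1\leq e_y<0$. A self-avoiding path then becomes a cheap thread, by executing its edges one after another. An added edge $a\to b$ is executed as the hop $y\to b$ followed by the hop $a\to y$, at a cost at most $0.7+0.3$. Hence there is $s_0\in(0,1/2)$ such that, for $s\leq s_0$ and $\lambda_c/2\leq\lambda<\lambda_c$, connection probabilities in graph II decay exponentially.

Both graphs increase with the sites and with the active points, and their edges are shorter than $2$. Adding a site creates edges only within distance $2$ of it.

\st3 {\em A differential inequality.} Work with either graph on a large torus. Let $\Cc_v$ be the event that a path joins a vertex in $Q_0$ to a vertex in $Q_v$, and let $\chi=\sum_v\PM(\Cc_v)$. It will be shown that
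\begin{equation}\label{eq-ag}
\partial_\lambda\chi\leq C(\partial_s\chi+\chi)\,,
\end{equation}
uniformly in the torus, in $s\in[s_0/2,s_0]$ and in $\lambda$ in a compact subset of $(0,\infty)$. Integrating along a line gives some $\alpha>0$ such that $\chi(\lambda+\alpha,s_0/2)\leq C\chi(\lambda-\alpha,s_0)$ for $\lambda=\lambda_{MA}$ and $\lambda=\lambda_c$. For graph I at $\lambda=\lambda_{MA}$, the right side is bounded uniformly in the torus, by exponential decay. So graph I does not percolate at $(\lambda_{MA}+\alpha,s_0/2)$, and $\lambda_c\geq\lambda_{MA}+\alpha$. Graph II at $\lambda=\lambda_c$ gives $\lambda_+\geq\lambda_c+\alpha$ in the same way.

Fix $v$, and call $Q_0,Q_v$ the terminals. Let $\Pi_z$ be the integral of $\PM(y\mbox{ pivotal})$ over the marked points $y$ in $Q_z$. Let $\Sigma_z$ be the probability that the activity of $z$ decides $\Cc_v$. Then $\partial_\lambda\PM(\Cc_v)=\sum\Pi_z$ and $\partial_s\PM(\Cc_v)=\sum\Sigma_z$. Put $B_j=B(z,3j\sqrt d)$. If $B_6$ meets one terminal and $y\in Q_z$ is pivotal, then either the terminals are close, or the cluster of the other terminal comes within a bounded distance of the first. Summed over $v$, such terms are at most $C\chi$. It therefore suffices to prove that, for the other $z$ and each $\varepsilon>0$,
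\begin{equation}\label{eq-loc}
\Pi_z\leq\sum_{z'\in B_6}(\varepsilon\,\Pi_{z'}+C_\varepsilon\Sigma_{z'})\,.
\end{equation}

Let $\mathcal P$ be the event that $\Cc_v$ fails while the clusters of both terminals meet $B_1$. Then $\Pi_z\leq C\PM(\mathcal P)$. Let $\PM'\leq C\PM$ be the law conditioned on all lattice points of $B_5$ being active. Activate these points one at a time. Either $\mathcal P$ persists, or one of them decides $\Cc_v$. Thus $\PM(\mathcal P)\leq\PM'(\mathcal P)+C\sum_{z'\in B_6}\Sigma_{z'}$. Under $\PM'$, the sites in $B_4$ affect only the edges incident to them, and each such edge depends only on its two marked ends.

\st4 {\em A coarser event.} Let $\mathcal F$ be the event that, after $B_3$ is emptied, $\Cc_v$ fails and both clusters meet $B_4$. It contains $\mathcal P$, and it is independent of the sites in $B_3$. Condition on everything outside $B_4$, and assume that $\Cc_v$ fails when $B_4$ is empty, since otherwise $\mathcal F$ is impossible. Let $O,O'$ be the sets of marked points of $B_4$ adjacent to the two exterior clusters. The event $\mathcal F$ requires two distinct sites, in $O$ and $O'$, so its conditional probability is at most $\lambda^2|O||O'|$.

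Both sets are stable under decreasing $|e|$, so at least a tenth of each has $|e|\leq0.1$. Sites in these two parts, together with a fine net of sites with $0<e\leq0.1$, realize $\Cc_v$. By the Harris inequality, $\Cc_v$ has conditional probability at least $c|O||O'|$. Its complement has conditional probability at least $c$, since $B_4$ may be empty. The Poincar\'e inequality in $B_4$ now gives
$$
\PM'(\mathcal F)\leq C\sum_{z'\in B_6}\Pi_{z'}\,.
$$

\st5 {\em Bridges.} Let $\xi_0$ be the configuration with $B_1$ emptied. On $\mathcal P$, its two clusters are disjoint and contain sites $u,u'\in B_2\setminus B_1$. A {\em bridge} for $u,u'$ is a finite set of marked points of $B_2$, adjacent to no site of $\xi_0$ other than $u,u'$, which connects $u$ to $u'$ if and only if $z$ is active.

For almost every $\xi_0$ and every pair $u\neq u'$, an independent Poisson sample in $B_2$ is a bridge with positive probability. Here is a construction. Let $\tau$ be small. On a line through $z$, put sites $a,b$ near the coordinates $-0.6$ and $0.6$, with energies in $(0,\tau/2)$. For graph I, also put sites near the coordinates $-0.05$ and $0.05$, with energies near $0.4$ and $-0.4$. The four sites then form a path whose middle edge is blocked. In both graphs, $a$ is connected to $b$ exactly when $z$ is active.

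Since $d\geq2$, there are disjoint arcs in $B_2$ from $u$ to $a$ and from $u'$ to $b$ which avoid all other sites. Along them put sites at spacings below $\tau/2$, with $1-2\tau<|e|<1-\tau$, and with the sign of $e_u$ and of $e_{u'}$ respectively. Such a site has no neighbor farther than $2\tau$. For small $\tau$ this is a bridge, and it remains one under small perturbations.

Call $\xi_0$ {\em $k$-regular} if it has at most $k$ sites in $B_2$ and if, for each pair of them, the sample is a bridge of at most $k$ points with probability at least $1/k$. This depends only on the sites in $B_3$, and it fails with a probability $\varepsilon_k\to0$, uniformly in $\lambda$. By independence,
$$
\PM'(\mathcal P,\mbox{ not regular})\leq\varepsilon_k\,\PM'(\mathcal F)\,.
$$
In the regular case, adding the sample to $\xi_0$ makes $z$ decide $\Cc_v$ with probability at least $1/k$. The superposition is a Poisson process with doubled intensity in $B_2\setminus B_1$. On configurations with at most $2k$ sites there, its density with respect to the original law is at most $4^k$. So $\PM'(\mathcal P,\mbox{ regular})\leq Ck4^k\Sigma_z$. With step 4 and $k$ large, this proves \eqref{eq-loc}, hence \eqref{eq-ag}.
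\epf

\section{Mott's law}\label{sect-mott}

\noindent The bath now acts only on the contacts. This section proves the main result.

\begin{theorem}\label{th-mott}
Let $d\geq2$, $k_BT_0=\lambda_c/(n_Fr^d)$ and $\zeta_c=(T_0/T)^{1/(d+1)}$. For every $\varepsilon>0$ there is $\beta_0$ such that, for each $\beta\geq\beta_0$, almost surely for all large $L$,
$$
e^{-(1+\varepsilon)\zeta_c}\leq L^2g_L\leq e^{-(1-\varepsilon)\zeta_c},\qquad
e^{-(1+\varepsilon)\zeta_c}\leq L^{2-d}G_L\leq e^{-(1-\varepsilon)\zeta_c}\,.
$$
\end{theorem}

\noindent The proof is given in Section~\ref{ssect-end}, after a test function and two comparison inequalities have been obtained.

\subsection{A Test Function}

\begin{proposition}\label{prop-test}
Let $\lambda<\lambda_c$ and $0<\delta<1/10$. For each large $\beta$, almost surely for all large $L$, the following holds. If $\Lambda_0,\Lambda_1\subset\Lambda_L$ are nonempty and at least $L/4$ lattice spacings apart in some coordinate for every pair of their points, there is a function $f$ with $\nabla_xf=0$ on $\Lambda_0$, $\nabla_xf=1$ on $\Lambda_1$, and
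$$
\Ee^{kin}(f)\leq C\zeta^2L^{d-2}e^{-(1-2\delta)\zeta}\,.
$$
\end{proposition}

\pf 1)- Divide space into closed cubic blocks $b$ of side $R$, and let $b^+$ be the concentric cube of side $3R$. Call $b$ {\em bad} if a thread of impurities contained in $b^+$, of cost at most $1-\delta$, meets both $b$ and $\partial b^+$. By (P), this has probability at most $CR^d\theta_{R-1}(\lambda)+o(1)$. By Proposition~\ref{prop-sub}, it is below any given $\vartheta$ if $R$, and then $\beta$, are large.

Blocks whose indices agree modulo $4$ are bad independently. Put $k=\lfloor L/(4Rr\zeta)\rfloor$. There are at most $Ck^d3^{dk}$ self-avoiding paths of $k$ touching blocks meeting the sample. A given one is at least half bad with probability at most $2^k\vartheta^{k/(2\cdot4^d)}$. Fix $\vartheta$ small. By the Borel-Cantelli lemma, for large $L$ every curve in the sample from $\Lambda_0$ to $\Lambda_1$ meets at least $k/2$ blocks that are not bad.

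\st2 Let $E_b(\eta)$ be the sum of $|e_z|$ over the excited sites in $b^+$. Call a hop $m:\eta\to\eta'$ between $x$ and $y$ {\em expensive for $b$} if the segment $[x,y]$ meets $b^+$ and
$$
|x-y|+\max(E_b(\eta),E_b(\eta'))>1-\delta\,.
$$
Give $m$ the weight $h(m)=(2/k)\,\#\{b\,;\,m\mbox{ is expensive for }b\}$. Allow also creations and annihilations on $\Lambda_0\cup\Lambda_1$. They have the weight $0$ on $\Lambda_0$, and the weights $+1$ and $-1$ respectively on $\Lambda_1$.

{\em No cycle of moves has negative weight.} To prove this, repeat the cycle periodically, with one move at each integer time. To a move that puts an electron on $x$, associate a {\em successor}. It is the next move involving $x$ if $e_x>0$, and the previous one if $e_x<0$. In both cases the successor takes an electron from $x$, and $x$ is excited between the two moves. This is a bijection from the moves that fill a site onto the moves that empty one, and it commutes with the period. So the moves of one period split into closed loops of hops, and open sequences that start with a creation and end with an annihilation.

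Only an open sequence going from $\Lambda_0$ to $\Lambda_1$ could have negative weight. Follow it in the periodic history, without reducing times modulo the period. Its hops form a thread, whose intervals $I_i$ are distinct maximal intervals of excitation. Let $b$ be a block which is not bad and is met by this thread. A sub-arc in $b^+$ joins $b$ to $\partial b^+$, so its cost exceeds $1-\delta$. The function $W$ of this sub-arc is at most $E_b$ of the current configuration. Hence one of its hops is expensive for $b$. There are at least $k/2$ such blocks, so the hops weigh at least $1$. This compensates the final annihilation.

Define $f(\eta)$ as the least weight of a sequence of moves from the empty configuration to $\eta$. Then $f(\eta')-f(\eta)$ is at most the weight of any move $\eta\to\eta'$. Applying this to a move and to its inverse gives the required values of $\nabla_xf$, and $|f(\eta')-f(\eta)|\leq h(m)$ for hops.

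\st3 A segment $[x,y]$ meets at most $C(1+|x-y|)$ of the cubes $b^+$. Therefore
$$
\Ee^{kin}(f)\leq\frac C{k^2}\sum_b\;\sum_{m\text{ expensive for }b}(1+|x-y|)\,c(m)\,.
$$
Fix $b,x,y$, and sum first over the occupation numbers outside $b^+\cup\{x,y\}$. For $a>1-\delta$ one has $e^{-\zeta a}\leq e^{-(1-2\delta)\zeta}e^{-\delta\zeta a}$. So, by \eqref{eq-c}, the sum of $c(m)$ over the expensive hops from $x$ to $y$ is at most
$$
\kappa\,e^{-(1-2\delta)\zeta}e^{-\delta\zeta|x-y|}\,Y_b\,,\qquad Y_b=\prod_{z\in b^+}\big(1+e^{-\delta\zeta|e_z|}\big)\,.
$$
The sum of $(1+|x-y|)e^{-\delta\zeta|x-y|}$ over the lattice pairs whose segment meets $b^+$ is at most $C\zeta^d$. Moreover $\EM Y_b\leq\exp(C\zeta^d/\beta)\leq2$ for large $\beta$, because $\beta$ is proportional to $\zeta^{d+1}$. At fixed $\beta$, the $Y_b$ are bounded and have a finite range of dependence. By Hoeffding's inequality and the Borel-Cantelli lemma, $\sum_bY_b\leq Ck^d$ for large $L$. Since $k\leq CL/\zeta$, the result follows.
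\epf

\subsection{Moving Particles}

The first lemma is the moving particle lemma of Quastel \cite{Q}, see also \cite{FMa}. A proof is included because the dependence on $K$ matters.

\begin{lemma}\label{lem-mpl}
Let $u_0,\dots,u_k$ be distinct impurities whose fields $\alpha_u=\beta(\epsilon_u-\mu)$ lie in $[-K,K]$. Then $D_{u_0u_k}\leq e^{4K}\sum_iD_{u_{i-1}u_i}$. Moreover, for any two impurities,
\begin{equation}\label{eq-flip}
\sqrt{\nu_x(1-\nu_x)}\;F_x\leq D_{xy}+F_y\,.
\end{equation}
\end{lemma}

\pf Take three sites $x,y,z$ and freeze the others. Let $a_{xy}$ be the difference of the values of $f$ when a single particle is at $x$ or at $y$. Let $b_{xy}$ be the same for a single hole. Then $D_{xy}^2$ is the mean of $(1-\nu_z)a_{xy}^2+\nu_zb_{xy}^2$. Also $a_{xz}=a_{xy}+a_{yz}$, and likewise for $b$. Both $\nu_y/\nu_z$ and $(1-\nu_y)/(1-\nu_z)$ are at most $e^{|\alpha_y-\alpha_z|}$. Minkowski's inequality gives
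$$
D_{xz}\leq e^{|\alpha_y-\alpha_z|/2}D_{xy}+e^{|\alpha_y-\alpha_x|/2}D_{yz}\,.
$$
So $\tilde D_{xy}=e^{-(\alpha_x+\alpha_y)/2}D_{xy}$ satisfies $\tilde D_{xz}\leq\tilde D_{xy}+\tilde D_{yz}$ whenever $\alpha_y\leq\min(\alpha_x,\alpha_z)$.

Replace the fields at $u_0$ and $u_k$ by $K$. This does not change $D_{u_0u_k}$, and it multiplies the other $D$'s by at most $e^{2K}$. Split the sequence repeatedly at an interior site of largest field. This gives $\tilde D_{u_0u_k}\leq\sum_i\tilde D_{u_{i-1}u_i}$, and the first claim follows.

For \eqref{eq-flip}, write $f_{ij}$ for $f$ at $\eta_x=i$, $\eta_y=j$. According to the value of $\eta_y$, $\nabla_xf$ equals $f_{10}-f_{01}$ plus either $f_{01}-f_{00}$ or $f_{11}-f_{10}$. The last two differences occur in $F_y^2$ with the weights $1-\nu_x$ and $\nu_x$.
\epf

\noindent The second lemma shows that a thread remains usable when its sites are not in their ground state.

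\begin{lemma}\label{lem-link}
If $u,v$ are consecutive hubs of a chain of Proposition~\ref{prop-chains}, then $D_{uv}^2\leq Ce^{(1+7\delta)\zeta}\sum\Ee_{xy}$, where the sum runs over the steps of the thread joining them.
\end{lemma}

\pf Let $\eta_u=1$ and $\eta_v=0$. Cut the thread at each visit to a site that is excited in $\eta$, and erase the loops in the resulting sequence of cut points. This leaves distinct sites $u=w_0,w_1,\dots,w_l=v$ and threads $\tau_i$ from $w_{i-1}$ to $w_i$. The interior sites of the $\tau_i$ are unexcited in $\eta$, while $w_1,\dots,w_{l-1}$ are excited.

Execute the $\tau_i$ one at a time, with $\tau_i$ before $\tau_{i+1}$ if $\eta_{w_i}=0$, and after it if $\eta_{w_i}=1$. Such an order exists, since any orientation of a path is acyclic. When $\tau_i$ is executed, $w_{i-1}$ is occupied and $w_i$ is empty. The total effect is to move an electron from $u$ to $v$, in at most $M$ hops.

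Meanwhile $w_1,\dots,w_{l-1}$ never contribute more to the energy than they do in $\eta$, and $u,v$ contribute at most $2\delta$. So each of these hops $m:\xi\to\xi'$, between sites $x$ and $y$, satisfies
$$
|x-y|+\max(E(\xi),E(\xi'))\leq E(\eta)+1+5\delta\,.
$$
By \eqref{eq-c}, $\pi(\eta)\leq\kappa^{-1}e^{(1+5\delta)\zeta}c(m)$. A given hop is used by at most $2^{M+1}$ configurations $\eta$. The Cauchy-Schwarz inequality and the bound $\nu_u(1-\nu_v)\geq e^{-2\delta\zeta}/4$ finish the proof.
\epf

\subsection{Proof of Theorem~\ref{th-mott}}\label{ssect-end}

By \eqref{eq-zeta}, $\zeta(\lambda)=(\lambda/\lambda_c)^{1/(d+1)}\zeta_c$. Below, $\lambda$ is taken close to $\lambda_c$ and $\delta$ small, depending on $\varepsilon$. Powers of $\zeta$ and $\beta$ are then absorbed by the exponentials when $\beta$ is large.

\st1 {\em Upper bounds.} Let $\lambda<\lambda_c$. Proposition~\ref{prop-test}, with $\Lambda_1=\Lambda^-$ and $\Lambda_0=\Lambda^+$, gives a function with $\Gg(f)=\Ee^{kin}(f)$. By \eqref{eq-dir}, this bounds $G_L$ as required.

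Next take $\Lambda_0=\Lambda^-\cup\Lambda^+$, and let $\Lambda_1$ consist of the impurities with first coordinate in $[L/3,2L/3]$. Then $\Ee(f)=\Ee^{kin}(f)$, and $f-\sum_{x\in\Lambda_1}n_x$ does not depend on the occupation of $\Lambda_1$. Hence, by the law of large numbers,
$$
{\rm Var}_\pi f\geq\sum_{x\in\Lambda_1}\nu_x(1-\nu_x)\geq cL^d/\beta\,.
$$
This gives $g_L\leq C\beta\zeta^2L^{-2}e^{-(1-2\delta)\zeta}$.

\st2 {\em Short distances.} From now on $\lambda>\lambda_c$. In this step, lengths are in lattice spacings. Almost surely for large $L$, every cube of side $C(\log L)^{1/d}$ in the sample contains an impurity, and so does every $(d-1)$-dimensional cube of side $C\log L$ in a contact face. Since $d\geq2$, a hop of length $C(\log L)^{1/d}$ has a rate at least $L^{-o(1)}$.

Let $\Ee^{(x)}$ be the sum of the terms of $\Ee$ located within $(\log L)^4$ of $x$, so that $\sum_x\Ee^{(x)}\leq L^{o(1)}\Ee$. Apply Lemma~\ref{lem-mpl}, with $K=\beta|\Delta|$, to a path of such short hops. This gives
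\begin{equation}\label{eq-rough}
D_{xy}^2\leq L^{o(1)}\Ee^{(x)}\qquad\mbox{if }\;|x-y|\leq(\log L)^3\,.
\end{equation}
Let $u^-,u^+$ be the ends of a chain. Each is close to an impurity of the corresponding contact. So \eqref{eq-flip} and \eqref{eq-rough} give
\begin{equation}\label{eq-end}
F_{u^\pm}^2\leq L^{o(1)}\Ee^{(u^\pm)}\,.
\end{equation}

\st3 {\em Along a chain.} For a chain $\cG$, let $\Ee_\cG$ be the sum of $\Ee_{xy}$ over all steps of its threads. The chains are disjoint, the hubs have bounded density and the threads have bounded length. Hence $\sum_\cG\Ee_\cG\leq C\Ee^{kin}$.

Let $u$ be a hub of $\cG$. Use Lemma~\ref{lem-mpl} with $K=\delta\zeta$, the Cauchy-Schwarz inequality and Lemma~\ref{lem-link}. They give $D_{uu^+}^2\leq CLe^{(1+15\delta)\zeta}\Ee_\cG$. Since $\nu_u(1-\nu_u)\geq e^{-\delta\zeta}/4$, \eqref{eq-flip} and \eqref{eq-end} imply
\begin{equation}\label{eq-hub}
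F_u^2\leq CLe^{(1+16\delta)\zeta}\,\Ee_\cG+L^{o(1)}\Ee^{(u^+)}\,.
\end{equation}

\st4 {\em The conductance.} For every $f$, one has $1=F_{u^-}(\Nn)\leq F_{u^-}(f)+F_{u^-}(f-\Nn)$. Bound the first term by \eqref{eq-hub} and the second by \eqref{eq-end}. Hops conserve $\Nn$, so all the terms that appear are terms of $\Gg(f)$. Squaring and summing over the chains gives
$$
cL^{d-1}\zeta^{1-d}\leq\big(CLe^{(1+16\delta)\zeta}+L^{o(1)}\big)\,\Gg(f)\,.
$$
By \eqref{eq-dir}, this is the lower bound on $G_L$.

\st5 {\em The gap.} Since $\pi$ is a product measure, ${\rm Var}_\pi f\leq\sum_x\nu_x(1-\nu_x)F_x(f)^2$. Apply \eqref{eq-flip} to the pair $x,u(x)$, then \eqref{eq-rough} and \eqref{eq-hub}. Each chain is used at most $CL\zeta^{d-1}$ times, so
$$
{\rm Var}_\pi f\leq\big(C\zeta^{d-1}e^{(1+16\delta)\zeta}L^2+L^{1+o(1)}\big)\,\Ee(f)\,.
$$
This is the required bound in the sector $S=\emptyset$ of Proposition~\ref{prop-sector}.

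If $\emptyset\neq S\neq\Lambda_L$, one of the short hops of step 2 joins $S$ to its complement, so $V_{X,Y}\geq L^{-o(1)}$. If $S=\Lambda_L$, then $V_{X,Y}\geq\Gamma_\star/2$. For large $L$, all the other sectors therefore lie far above $L^{-2}$.
\epf

\begin{rem}
Theorem~\ref{th-mott} determines the leading term of the exponent, and only that term. The convergence of $L^2g_L$ and $L^{2-d}G_L$ at fixed temperature is not proved here, and no numerical value is claimed for $\lambda_c$.
\end{rem}

\end{document}
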